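\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\To}{\mathbb{T}^2}
\newcommand{\Len}{\mathscr{L}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\Law}{\xrightarrow{d}}

\title{\normalsize\textbf{NODAL LENGTHS OF NON-GAUSSIAN RANDOM WAVES:\\ BERRY'S CANCELLATION AND THE LIMITS OF UNIVERSALITY}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
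\maketitle

\begin{abstract}
We determine the variance and the limit law of the nodal length of random Laplace eigenfunctions with independent, non-Gaussian coefficients. The coefficients must have all moments and a characteristic function with power decay. For spherical harmonics of degree $\ell$ in the standard basis, the Gaussian variance $\frac1{32}\log\ell$ and the central limit theorem are universal. If the third moment vanishes, the order $\log\ell$ and the central limit theorem hold in \emph{every} orthonormal basis, but the constant can change. On the torus, the limit law is the same as for Gaussian coefficients and the variance is multiplied by an explicit factor. The proofs replace Wiener chaos by an expansion in Appell polynomials, whose quadratic term is a boundary flux up to a negligible error.\\
{\bf Keywords:} Appell Polynomials; Berry's Cancellation; Central Limit Theorems; Nodal Sets; Random Waves; Universality.\\
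{\bf AMS Classification:} 60G60, 60F05, 58J50, 33C55
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The model}

Let $\M$ be the unit sphere $\Sp$ or the torus $\To=\R^2/\mathbb Z^2$, with area measure $dx$. Let $\mathcal E$ be an eigenspace of $-\Delta$, with eigenvalue $\lambda>0$ and dimension $N$, and let $Y_1,\dots,Y_N$ be a real orthonormal basis of $\mathcal E$. We study the {\bf random wave}
\[
f(x)=\sqrt{\frac{\area(\M)}{N}}\,\sum_{j=1}^N a_jY_j(x),
\]
where the $a_j$ are independent copies of a real random variable $a$. The {\bf high-energy limit} is $N\to\infty$.

On the sphere, $\lambda=\ell(\ell+1)$, $N=2\ell+1$, and $f$ has covariance $P_\ell(x\cdot y)$, where $P_\ell$ is the Legendre polynomial. The {\bf standard basis} consists of $Y_{\ell0}$ and of $\sqrt2\,\mathrm{Re}\,Y_{\ell m}$, $\sqrt2\,\mathrm{Im}\,Y_{\ell m}$, $1\le m\le\ell$.

On the torus, $\lambda=4\pi^2n$ and $N=\#\Lambda$, where $\Lambda=\{\xi\in\mathbb Z^2:|\xi|^2=n\}$. There we always use the standard basis $\sqrt2\cos(2\pi\xi\cdot x)$, $\sqrt2\sin(2\pi\xi\cdot x)$, $\xi\in\Lambda/\pm$. We write $r(x-y)$ for the covariance, $\theta_\xi$ for the argument of $\xi$, and $\varrho_n=N^{-1}\sum_{\xi\in\Lambda}\cos4\theta_\xi$.

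\medskip
\noindent{\bf Standing assumption.} {\it The variable $a$ is centred, has unit variance and finite moments of all orders, and $|\E e^{ita}|=O(|t|^{-\delta})$ as $|t|\to\infty$, for some $\delta>0$.}
\medskip

The decay condition holds for every density of bounded variation, such as the uniform or the centred exponential one, and for $\sqrt2$ times the cosine of a uniform phase. It rules out atoms. We set
\[
\mu:=\tfrac12\Var[a^2]=\tfrac12(\E a^4-1)>0,
\]
so that $\mu=1$ for Gaussian coefficients. Our object is the {\bf nodal length}
\[
\Len(D):=\mathcal H^1\big(f^{-1}(0)\cap D\big).
\]
On the sphere, $D$ is either $\Sp$ or a fixed domain with piecewise $C^1$ boundary. On the torus, $D=\To$.

\medskip
\noindent{\bf Some notation.} The constants $c,C>0$, and those implicit in $O(\cdot)$, may depend on $D$ and on the law of $a$. They never depend on the eigenspace or on the basis. For arrays, $|\cdot|$ and $\|\cdot\|$ denote the Euclidean norm. The symbol $\|\cdot\|_p$ is the $L^p$ norm, on $\M$ or on the probability space.

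\subsection{Fluctuations of nodal sets}

Berry \cite{Be02} predicted that the nodal length of a Gaussian random wave fluctuates much less than the slow decay of correlations would suggest. This is known as {\bf Berry's cancellation}. Its rigorous forms on the sphere and on the torus are as follows.

\begin{Thm}\label{t:gauss}
Let $a$ be Gaussian.
\begin{enumerate}
\item[\bf 1.] {\rm(See \cite{Wi10})} On the sphere, $\Var[\Len(\Sp)]=\frac1{32}\log\ell+O(1)$.
\item[\bf 2.] {\rm(See \cite{MRW20})} Let $M_\ell=-\frac1{96}\sqrt{\lambda/2}\int_{\Sp}(f^4-6f^2+3)\,dx$. Then $\Var[\Len(\Sp)-M_\ell]=o(\log\ell)$, and $\Len(\Sp)$ is asymptotically normal.
\item[\bf 3.] {\rm(See \cite{KKW13,MPRW16})} On the torus, $\Var[\Len(\To)]\sim\frac{1+\varrho_n^2}{512}\frac{\lambda}{N^2}$. If $\varrho_n\to\varrho$, the standardized nodal length converges in distribution to
\[
\mathcal M_\varrho:=\frac{2-(1+\varrho)X_1^2-(1-\varrho)X_2^2}{2\sqrt{1+\varrho^2}},
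\]
where $X_1,X_2$ are independent standard Gaussian variables.
\end{enumerate}
\end{Thm}

The planar analogue is proved in \cite{NPR19}. Recent refinements, such as \cite{Gr26,ST26,XZ26}, also concern Gaussian waves.

For other coefficients, the results we know of in dimension two concern the first order. Angst, Pham and Poly \cite{APP18} proved that the mean nodal length of bivariate trigonometric polynomials is universal. Sartori and Wigman \cite{SW21} obtained the leading term of the mean for non-Gaussian band-limited functions. Chang, Nguyen, Nguyen and Vu \cite{CNNV20} treated the intersections of toral nodal lines with a curve. In dimension one, variances are understood and are not universal: for the zeros of random trigonometric polynomials, the leading constant involves $\E a^4$ \cite{BCP19,DNN22}.

\subsection{The main question}

To our knowledge, neither the order of the variance nor a limit law of $\Len$ has been established for any non-Gaussian law of $a$.

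\medskip
\noindent{\bf Question A.} {\it Does Berry's cancellation survive when the coefficients are not Gaussian? If it does, which parts of Theorem \ref{t:gauss} are universal?}
\medskip

We answer both parts for all laws that satisfy the standing assumption. The plan comes from the work of Notarnicola, Peccati and Vidotto \cite{NPV23} on Berry's planar model, which builds on \cite{NPR19}. They split the nodal length into three pieces. The second chaotic projection is a flux through the boundary of the domain, by Green's formula. The fourth projection carries the fluctuations. The rest has a variance controlled by the area.

Here there is no Wiener chaos, and the law of $(f(x),\nabla f(x))$ varies with $x$. At points where one basis function is large, this law need not be close to Gaussian. We recover the splitting in three steps:
\begin{enumerate}
\item[\bf(I)] expand the length density at each point in the Appell polynomials of the \emph{actual} law of $(f(x),\nabla f(x))$, and show that the remainder decorrelates quickly;
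\item[\bf(II)] show that the terms of degree less than four reduce to the boundary flux of \cite{NPV23}, up to a negligible error;
\item[\bf(III)] compute the variance and the cumulants of the quartic term.
\end{enumerate}
The only information on the basis needed in {\bf(I)} and {\bf(II)} is Sogge's $L^6$ bound, which is just strong enough.

Several tools are borrowed. Appell expansions come from the theory of linear processes \cite{GS86,AT87}. Edgeworth expansions were applied to variances of zero counts in \cite{BCP19}, and Sogge's estimates were applied to non-Gaussian nodal volumes in \cite{SW21}. Our normality criterion is of the kind found in \cite{dJ90,NPRe10}.

\section{Main results}

\subsection{Spherical harmonics}

Let $V_\ell(D)$ be the variance of $\Len(D)$ for Gaussian coefficients. It does not depend on the basis, and we will see that $c\log\ell\le V_\ell(D)\le C\log\ell$ for large $\ell$.

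\begin{Thm}[Arbitrary bases]\label{t:any}
Let $\M=\Sp$ and $\E a^3=0$. Choose any orthonormal basis for each $\ell$. The following hold as $\ell\to\infty$.
\begin{enumerate}
\item[\bf 1.] $\E\Len(D)=\area(D)\sqrt{\lambda/8}+O(\sqrt\ell)$.
\item[\bf 2.] There are weights $\omega_0,\omega_1,\omega_2\ge0$ with sum $1$, which depend on $\ell$, $D$ and the basis but not on the law of $a$, such that
\[
\Var[\Len(D)]=(\omega_0+\omega_1\mu+\omega_2\mu^2)\,V_\ell(D)+O(\sqrt{\log\ell}).
\]
In particular, the variance has exact order $\log\ell$.
\item[\bf 3.] $\displaystyle\frac{\Len(D)-\E\Len(D)}{\sqrt{\Var[\Len(D)]}}\Law\mathcal N(0,1)$.
\end{enumerate}
\end{Thm}

The weights are given in \eqref{e:omega}. In the standard basis the fourth moment drops out, and no condition on the third moment is needed.

\begin{Thm}[Universality in the standard basis]\label{t:std}
In the standard basis of $\Sp$, Points {\bf 1} and {\bf 3} of Theorem \ref{t:any} hold whatever the value of $\E a^3$, and $\Var[\Len(D)]=V_\ell(D)+O(\sqrt{\log\ell})$. In particular,
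\[
\Var[\Len(\Sp)]=\frac1{32}\log\ell+O(\sqrt{\log\ell}).
\]
\end{Thm}

The next statement shows that universality of the constant is a property of the basis.

\begin{Thm}[Dependence on the basis]\label{t:basis}
Let $\M=\Sp$ and $\E a^3=0$.
\begin{enumerate}
\item[\bf 1.] If $N^{-1}\sum_j\|Y_j\|_4^4=o(\log\ell)$, then $\Var[\Len(D)]\sim V_\ell(D)$.
\item[\bf 2.] There are a sequence of orthonormal bases and a constant $c_0>0$, both independent of the law of $a$, for which
\[
\liminf_{\ell\to\infty}\left|\frac{\Var[\Len(\Sp)]}{\frac1{32}\log\ell}-1\right|\ge c_0\,|\E a^4-3|.
\]
\end{enumerate}
\end{Thm}

\subsection{Arithmetic random waves}

On the torus the constant is not universal, but the limit law is.

\begin{Thm}\label{t:torus}
Let $\M=\To$. Along any sequence of eigenspaces with $N\to\infty$,
\[
\E\Len(\To)=\sqrt{\lambda/8}\,\big(1+O(N^{-1})\big),\qquad
\Var[\Len(\To)]\sim\mu^2\,\frac{1+\varrho_n^2}{512}\,\frac{\lambda}{N^2}.
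\]
If moreover $\varrho_n\to\varrho$, the standardized nodal length converges in distribution to $\mathcal M_\varrho$.
\end{Thm}

\begin{Rem}
Two cases are not covered. The first is that of laws with atoms, such as random signs. The second is that of a nonzero third moment combined with a general basis of spherical harmonics.
\end{Rem}

\subsection{Reduction to a quartic polynomial}

All four theorems follow from one approximation. Using a measurable orthonormal frame (the one of spherical coordinates on $\Sp$), set
\[
v_j=(u_j,w_j):=\sqrt{\frac{\area(\M)}N}\,\Big(Y_j,\sqrt{2/\lambda}\,\nabla Y_j\Big)\in\R\times\R^2,\qquad V_x:=\sum_ja_jv_j(x).
\]
Then $\sum_jv_j(x)\otimes v_j(x)$ is the identity matrix for every $x$. On the sphere this follows from rotation invariance, and on the torus from the invariance of $\Lambda$ under a quarter turn.

For a random vector $Z$ with all moments, the {\bf Appell polynomials} $\wick{z^{\otimes k}}$ are defined by the formal expansion
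\[
\frac{e^{s\cdot z}}{\E e^{s\cdot Z}}=\sum_{k\ge0}\frac{\langle s^{\otimes k},\wick{z^{\otimes k}}\rangle}{k!}.
\]
Taking $Z=(a_1,\dots,a_N)$ gives the Wick monomials $\wick{a_{j_1}\cdots a_{j_k}}$. They factorize over distinct indices, with $\wick{a_j}=a_j$ and $\wick{a_j^2}=a_j^2-1$. For an array $T$ with $k$ indices, put
\[
I_k(T):=\sum_{j_1,\dots,j_k}T_{j_1\dots j_k}\,\wick{a_{j_1}\cdots a_{j_k}}.
\]
Let $\mathfrak q(u,w):=\frac1{128}(8u^4-8u^2|w|^2-|w|^4)$, and let $T^D$ be the symmetric array of the quartic form
\begin{equation}\label{e:TD}
\R^N\ni t\longmapsto\sqrt{\lambda/2}\int_D\mathfrak q\Big(\sum_jt_jv_j(x)\Big)dx .
\end{equation}

\begin{Prop}\label{p:red}
Assume that $\E a^3=0$ or that the basis is standard. Then the estimates of the mean in Theorems \ref{t:any} and \ref{t:torus} hold, and
\[
\big\|\Len(D)-\E\Len(D)-I_4(T^D)\big\|_2=
\begin{cases}O(1)&\text{on }\Sp,\\ o(\sqrt\lambda/N)&\text{on }\To.\end{cases}
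\]
\end{Prop}

\section{Proof of the main results}

\subsection{Preliminaries}

\noindent{\bf Cells.} Partition $\M$ into cells $Q$ of diameter at most $\lambda^{-1/2}$, each containing a ball of radius $c\lambda^{-1/2}$. Let $Q^*$ be the $\lambda^{-1/2}$-neighbourhood of $Q$. Interior elliptic estimates give, for $h\in\mathcal E$, $m\le2$ and $1\le p\le6$,
\begin{equation}\label{e:ell}
\sup_Q|\lambda^{-m/2}\nabla^mh|^p\le C\lambda\int_{Q^*}|h|^p .
\end{equation}
Define $\eta_Q^6:=\sum_j\sup_Q|v_j|^6$, and $\eta(x):=\eta_Q$ for $x\in Q$. Since $\sum_j|v_j|^2=3$, we have $\max_j|v_j|\le\eta$ and $\sum_j|v_j|^4\le\sqrt3\,\eta^3$. Set
\[
S(x):=\sum_jv_j(x)^{\otimes3},\qquad b(x):=\eta(x)^3+|\E a^3|\,|S(x)|.
\]

\begin{Lem}\label{l:b}
Assume that $\E a^3=0$ or that the basis is standard. On the sphere, $\sum_Q\eta_Q^6\le C\ell$ and $\|b\|_2^2\le C/\ell$. On the torus, $\eta_Q\le CN^{-1/3}$ and $\|b\|_2^2\le CN^{-2}$.
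\end{Lem}

\begin{proof}
Sogge's theorem \cite{So86} states that $\|Y\|_6\le C\ell^{1/6}\|Y\|_2$ for every spherical harmonic $Y$ of degree $\ell$. By \eqref{e:ell},
\[
\sum_Q\eta_Q^6\le C\lambda N^{-3}\sum_j\|Y_j\|_6^6\le C\ell,
\]
and hence $\int\eta^6\le C/\ell$. On the torus, $|v_j|\le CN^{-1/2}$ gives $\eta^6\le CN^{-2}$.

It remains to bound $S$ in the standard bases. If $Y_j$ has order $m$, the entries of $v_j^{\otimes3}$ contain only the longitudinal frequencies $\pm m,\pm3m$. On the torus they contain only the frequencies $\pm\xi,\pm3\xi$. In both cases, each $v_j^{\otimes3}$ is orthogonal in $L^2(\M)$ to all but at most six of these functions. Therefore $\int|S|^2\le6\int\eta^6$.
\end{proof}

\noindent{\bf The covariance.} Let $K(x,y):=\sum_jv_j(x)\otimes v_j(y)$ be the covariance of $V_x$ and $V_y$, and put
\[
\Gamma_k:=\sup_x\int|K(x,y)|^kdy,\qquad k_{QQ'}:=\sup_{Q\times Q'}|K|.
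\]
On the sphere, the bound $|P_\ell(\cos\theta)|\le C(1+\ell\sin\theta)^{-1/2}$ (see \cite[Theorem 7.3.3]{Sz75}) and \eqref{e:ell} give $|K(x,y)|\le C(1+\ell\,\mathrm{dist}(x,\{y,-y\}))^{-1/2}$. Hence
\begin{equation}\label{e:Ks}
\Gamma_4\le C\ell^{-2}\log\ell,\qquad\Gamma_5\le C\ell^{-2},\qquad\sum_{Q'}k_{QQ'}^{14}\le C .
\end{equation}
On the torus, four points of $\Lambda$ with zero sum cancel in pairs, so $\int r^4\le3N^{-2}$. Moreover $\int r^6=o(N^{-2})$ as $N\to\infty$, by a result of Bourgain published in \cite{KKW13}. With \eqref{e:ell} and the Cauchy--Schwarz inequality, this yields
\begin{equation}\label{e:Kt}
\Gamma_5=o(N^{-2}),\qquad\sum_{Q,Q'}k_{QQ'}^{14}=o(\lambda^2N^{-2}).
\end{equation}

For $g\in L^2(\M;(\R^3)^{\otimes k})$, define the array
\[
\mathsf T_k[g]_{j_1\dots j_k}:=\int\big\langle g(x),v_{j_1}(x)\otimes\dots\otimes v_{j_k}(x)\big\rangle\,dx .
\]
Its squared norm is at most $\iint|g(x)|\,|K(x,y)|^k|g(y)|\,dx\,dy$. Also, $\int|\sum_jt_jv_j|^2=3\,\area(\M)|t|^2/N$ for $t\in\R^N$. This identity bounds the adjoint of $\mathsf T_1$, and it gives $\Gamma_2\le C/N$. Since $|K|\le3$, Schur's test shows that for all $k\ge1$,
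\begin{equation}\label{e:T}
\|\mathsf T_k[g]\|^2\le\Gamma_k\|g\|_2^2\qquad\text{and}\qquad\|\mathsf T_k[g]\|^2\le C_kN^{-1}\|g\|_2^2 .
\end{equation}

\noindent{\bf Three lemmas.} The proofs of the following statements are in the appendices.

Call $Z=\sum_j\xi_jh_j$ an {\bf $\eps$-admissible sum} in $\R^3$ or $\R^6$ if the sum is finite, the $\xi_j$ are independent, each $\xi_j$ is either standard Gaussian or distributed as $a$, the deterministic vectors $h_j$ satisfy $|h_j|\le2\eps$, and the covariance matrix of $Z$ has spectrum in $[\frac12,2]$. We fix the integer $q=5000$.

\begin{Lem}[Comparison]\label{l:comp}
There is $\eps_0\in(0,\frac14)$ with the following property. Let $\eps\le\eps_0$, and let $Z,Z'$ be $\eps$-admissible sums whose covariance matrices differ by at most $2\eps$ in norm. Then $Z,Z'$ have densities $p,p'$, and for every $m$:
\begin{enumerate}
\item[\rm(a)] $|\nabla^kp(z)|+|\nabla^kp'(z)|\le C_m(1+|z|)^{-m}$ for $k\le q+4$;
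\item[\rm(b)] $p=p'+\Pi(\nabla)p'+e$, where $\Pi$ is a polynomial of degree at most $q$ and $|\nabla^ke(z)|\le C_m\eps^{14}(1+|z|)^{-m}$ for $k\le4$.
\end{enumerate}
The coefficients of $\Pi$ are bounded by $C$ times the largest difference between corresponding cumulants of $Z$ and $Z'$ of order at most $q$.
\end{Lem}

\begin{Lem}[Local moments]\label{l:loc}
For every cell $Q$ and every $|u|\le1$, we have $\|\mathcal H^1(f^{-1}(u)\cap Q)\|_4\le C\lambda^{-1/2}$.
\end{Lem}

For a symmetric array $T$ with four indices, let $\|T\|_*$ be the largest operator norm of $T$ viewed as an $N^k\times N^{4-k}$ matrix, $k=1,2,3$.

\begin{Lem}[Wick polynomials]\label{l:wick}
{\rm(a)} For $k\ge1$, $\E I_k(T)=0$ and $\|I_k(T)\|_2\le C_k\|T\|$.

{\rm(b)} If $T$ is symmetric with four indices, the cumulant of order $m\ge3$ of $I_4(T)$ is at most $C_m\|T\|_*\|T\|^{m-1}$ in absolute value.
\end{Lem}

\subsection{Proof of Proposition \ref{p:red}}

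\noindent{\bf Step 1: regularization.} For $0<\tau\le1$, let $\phi_\tau(u,w):=(2\tau)^{-1}\one_{\{|u|\le\tau\}}|w|$. By the coarea formula, for every Borel set $E$,
\[
\Len_\tau(E):=\sqrt{\lambda/2}\int_E\phi_\tau(V_x)\,dx=\frac1{2\tau}\int_{-\tau}^\tau\mathcal H^1(f^{-1}(u)\cap E)\,du .
\]
We have $\int\phi_\tau(z)(1+|z|)^{-4}dz\le C$, and $\|\Len_\tau(Q)\|_4\le C\lambda^{-1/2}$ by Lemma \ref{l:loc}. These are the only bounds on $\phi_\tau$ that we use, so all estimates below are uniform in $\tau$.

The coefficient vectors for which $0$ is a critical value of $f$ form a semialgebraic set. It is Lebesgue-null by Bulinskaya's lemma in the Gaussian case, so it lies in the zero set of a nonzero polynomial. Since $a$ has no atoms, $0$ is almost surely a regular value of $f$. Also $\mathbb P(f(x)=0)=0$ for each $x$, so almost surely $f^{-1}(0)\cap\partial D$ has zero length. It follows that $\Len_\tau(D)\to\Len(D)$ almost surely as $\tau\to0$. By the $L^4$ bound, the convergence also holds in $L^2$.

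Let $\gamma$ be the standard Gaussian density on $\R^3$, and put $g_k^\tau:=\frac{(-1)^k}{k!}\int\phi_\tau\nabla^k\gamma$. These tensors vanish for odd $k$. As $\tau\to0$, they converge to the Taylor coefficients $g_k$ of
\begin{equation}\label{e:taylor}
\frac{e^{-u^2/2}}{\sqrt{2\pi}}\,\E|G+w|=\frac12+\frac{|w|^2-2u^2}8+\mathfrak q(u,w)+O(|(u,w)|^6),
\end{equation}
where $G$ is a standard Gaussian vector in $\R^2$. Here we used the expansion $\E|G+w|=\sqrt{\pi/2}\,(1+|w|^2/4-|w|^4/64+\dots)$. In particular, $T^D=\sqrt{\lambda/2}\,\mathsf T_4[g_4\one_D]$.

\medskip
\noindent{\bf Step 2: the Appell expansion.} Call $Q$ \emph{good} if $\eta_Q\le\eps_0$, and let $U$ be the part of $D$ covered by good cells. On the torus all cells are good for large $N$. On the sphere, Lemma \ref{l:b} shows that at most $C\ell$ cells are not good. Thus
\begin{equation}\label{e:bad}
\area(D\setminus U)\le C/\ell,\qquad\|\Len_\tau(D\setminus U)\|_2\le C .
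\end{equation}
For $x\in U$, the sum $V_x$ is $\eta(x)$-admissible. Let $p_x$ be its density. With the Appell polynomials of $V_x$, define
\[
c_k(x):=\frac{(-1)^k}{k!}\int\phi_\tau\nabla^kp_x,\qquad
r_x(z):=\phi_\tau(z)-\sum_{k=0}^q\langle c_k(x),\wick{z^{\otimes k}}\rangle .
\]
Lemma \ref{l:comp}-(a) gives $|c_k(x)|\le C$ and $\int|r_x(z)|(1+|z|)^{-q-4}dz\le C$.

Differentiating an Appell polynomial of degree $k$ gives $k$ times one of degree $k-1$, and Appell polynomials of positive degree are centred. Integration by parts therefore yields
\begin{equation}\label{e:orth}
\int r_x\,\nabla^kp_x=0,\qquad0\le k\le q .
\end{equation}
Now compare $V_x$ with a Gaussian sum of the same vectors $v_j(x)$, which has density $\gamma$. The third cumulants differ by $\E a^3\,S(x)$, and the higher ones by $O(\sum_j|v_j(x)|^4)$. Lemma \ref{l:comp}-(b) gives
\begin{equation}\label{e:ck}
|c_k(x)-g_k^\tau|\le C\,b(x),\qquad0\le k\le4 .
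\end{equation}
By the generating function, $\wick{V_x^{\otimes k}}=\sum v_{j_1}(x)\otimes\dots\otimes v_{j_k}(x)\,\wick{a_{j_1}\cdots a_{j_k}}$. Hence
\begin{equation}\label{e:dec}
\Len_\tau(U)=\sqrt{\lambda/2}\int_Uc_0\,dx+\sqrt{\lambda/2}\,\sum_{k=1}^qI_k\big(\mathsf T_k[c_k\one_U]\big)+\sum_{Q\text{ good}}R_Q,
\end{equation}
where $R_Q:=\sqrt{\lambda/2}\int_{Q\cap D}r_x(V_x)\,dx$. Each $R_Q$ is centred, and $\|R_Q\|_2\le C\lambda^{-1/2}$ by Step 1.

\medskip
\noindent{\bf Step 3: the remainder.} Let $x,y\in U$, and suppose that
\[
\eps:=\max\big(\eta(x),\eta(y),|K(x,y)|\big)\le\eps_0 .
\]
Apply Lemma \ref{l:comp} to $Z=(V_x,V_y)$ and $Z'=(V_x,V'_y)$, where $V'$ is an independent copy of $V$. Then $p'=p_x\otimes p_y$. By \eqref{e:orth}, the function $r_x\otimes r_y$ integrates to zero against $p'+\Pi(\nabla)p'$. Only $e$ contributes, and so
\[
|\E[r_x(V_x)r_y(V_y)]|\le C\eps^{14}.
\]
Consequently, for all good cells $Q,Q'$,
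\begin{equation}\label{e:RR}
|\E[R_QR_{Q'}]|\le C\lambda^{-1}\big(\eta_Q^{14}+\eta_{Q'}^{14}+k_{QQ'}^{14}\big).
\end{equation}
Indeed, if $k_{QQ'}\le\eps_0$ we integrate the previous bound, and otherwise we use the Cauchy--Schwarz inequality.

On the torus, \eqref{e:RR}, \eqref{e:Kt} and Lemma \ref{l:b} give $\|\sum R_Q\|_2^2=O(\lambda N^{-14/3})+o(\lambda N^{-2})$.

On the sphere, we sort the good cells by the size of $\eta_Q$. Let $i_*:=\lceil\frac16\log_2\ell\rceil$. For $0\le i<i_*$, let $\mathcal Q_i$ consist of the good cells with $2^{-i-1}<\eta_Q\le2^{-i}$, and let $\mathcal Q_{i_*}$ consist of those with $\eta_Q\le2^{-i_*}$. Then $n_i:=\#\mathcal Q_i\le C\ell\,2^{6i}$. For $i<i_*$ this follows from Lemma \ref{l:b}, and for $i=i_*$ from the fact that there are $O(\ell^2)$ cells. By \eqref{e:RR} and \eqref{e:Ks},
\[
\Big\|\sum_{Q\in\mathcal Q_i}R_Q\Big\|_2\le\frac C\ell\big(n_i2^{-7i}+\sqrt{n_i}\big)\le C\big(2^{-i}+\ell^{-1/2}2^{3i}\big).
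\]
Summing over $i\le i_*$ gives $\|\sum R_Q\|_2\le C$.

\medskip
\noindent{\bf Step 4: the polynomial terms.} We use Lemma \ref{l:wick}-(a) and \eqref{e:T}. The terms of \eqref{e:dec} with $k\ge5$ have $L^2$ norm at most $C\sqrt{\lambda\Gamma_5}$. This is $O(1)$ on the sphere and $o(\sqrt\lambda/N)$ on the torus.

For $k\le4$, Lemma \ref{l:b}, \eqref{e:bad} and \eqref{e:ck} give
\begin{equation}\label{e:err}
\|c_k\one_U-g_k^\tau\one_D\|_2\le
\begin{cases}C\ell^{-1/2}&\text{on }\Sp,\\ CN^{-1}&\text{on }\To.\end{cases}
\end{equation}
For $1\le k\le4$, replacing $c_k\one_U$ by $g^\tau_k\one_D$ in \eqref{e:dec} costs at most $C\sqrt{\lambda/N}$ times \eqref{e:err} in $L^2$. This is $O(1)$ on the sphere and $O(\sqrt\lambda N^{-3/2})$ on the torus.

Now let $\tau\to0$, with the eigenspace fixed. Since $g_0=\frac12$, the case $k=0$ of \eqref{e:err}, together with \eqref{e:bad}, gives the estimates of the mean. Up to the error claimed in the proposition, we also obtain
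\[
\Len(D)-\E\Len(D)=I_2(B)+I_4(T^D),\qquad B:=\sqrt{\lambda/2}\,\mathsf T_2[g_2\one_D].
\]

\medskip
\noindent{\bf Step 5: the boundary flux.} By \eqref{e:taylor}, the eigenvalue equation and Green's formula,
\[
B_{jk}=\frac{\sqrt{\lambda/2}}{4\lambda}\int_D\big(\nabla u_j\cdot\nabla u_k-\lambda u_ju_k\big)\,dx=\frac18\int_{\partial D}u_j\,\langle w_k,\mathrm n\rangle\,d\mathcal H^1,
\]
where $\mathrm n$ is the outward normal. Since $\sum_ju_j^2=\sum_k\langle w_k,\mathrm n\rangle^2=1$, we get $\|B\|\le\frac18\mathcal H^1(\partial D)$. Thus $\|I_2(B)\|_2=O(1)$, and $I_2(B)=0$ when $D=\M$. \qed

\subsection{Proof of Theorem \ref{t:any}}\label{ss:any}

Point {\bf 1} is part of Proposition \ref{p:red}. Write $T=T^D$. The following estimates hold in every basis.

By \eqref{e:T} and \eqref{e:Ks}, $\|T\|^2\le C\log\ell$. For Gaussian coefficients, $\E I_4(T)^2=24\|T\|^2$, so Proposition \ref{p:red} gives
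\begin{equation}\label{e:V}
V_\ell(D)=24\|T\|^2+O(\sqrt{\log\ell}).
\end{equation}
In the Gaussian case, $E\mapsto\mathbf{Cov}[\Len(E),\Len(\Sp)]$ is a rotation-invariant signed measure, and hence a multiple of the area. The Cauchy--Schwarz inequality then gives $V_\ell(D)\ge(\area(D)/4\pi)^2V_\ell(\Sp)$. By Theorem \ref{t:gauss}-{\bf 1}, both $V_\ell(D)$ and $\|T\|^2$ have exact order $\log\ell$.

Next, let $A$ and $A'$ be arrays with $k$ and $4-k$ indices, where $1\le k\le3$. The second bound in \eqref{e:T} also holds for the adjoints $\mathsf T_k^*$, so
\[
|\langle T,A\otimes A'\rangle|\le C\sqrt\lambda\,\|\mathsf T_k^*A\|_2\,\|\mathsf T_{4-k}^*A'\|_2\le C\sqrt\lambda\,N^{-1}\|A\|\,\|A'\| .
\]
Therefore
\begin{equation}\label{e:star}
\|T\|_*\le C .
\end{equation}

Split $T=T^{(0)}+T^{(1)}+T^{(2)}+T^{(3)}$ according to the pattern of the indices. The part $T^{(0)}$ has four distinct indices, $T^{(1)}$ has one pair and two single indices, and $T^{(2)}$ has two different pairs. In $T^{(3)}$ some index appears at least three times. By \eqref{e:T} with $k=1$ and the proof of Lemma \ref{l:b},
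\begin{equation}\label{e:T3}
\|T^{(3)}\|^2\le4\sum_{j,k}T_{jjjk}^2\le\frac{C\lambda}N\sum_j\int|v_j|^6\le C .
\end{equation}

Now use $\E a^3=0$. The monomials $a_ia_ja_ka_l$, $(a_i^2-1)a_ja_k$ and $(a_i^2-1)(a_j^2-1)$, with distinct indices, form an orthogonal family. Their second moments are $1$, $\mu$ and $\mu^2$ times the Gaussian values. By \eqref{e:T3} and Lemma \ref{l:wick}-(a),
\[
\E I_4(T)^2=24\sum_{m=0}^2\mu^m\|T^{(m)}\|^2+O(\sqrt{\log\ell}).
\]
Together with Proposition \ref{p:red} and \eqref{e:V}, this proves Point {\bf 2}, with
\begin{equation}\label{e:omega}
\omega_m:=\frac{\|T^{(m)}\|^2}{\|T^{(0)}\|^2+\|T^{(1)}\|^2+\|T^{(2)}\|^2}.
\end{equation}
As $\mu>0$, the variance of $I_4(T)$ is at least $c\log\ell$. By Lemma \ref{l:wick}-(b) and \eqref{e:star}, every cumulant of order $m\ge3$ of the standardized $I_4(T)$ is $O((\log\ell)^{-1/2})$. Point {\bf 3} follows from the method of moments and Proposition \ref{p:red}. \qed

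\subsection{Proof of Theorem \ref{t:std}}

Let $\mathcal K$ be the integral operator with kernel $|K(x,y)|^2$, and write $T_{jj\cdot\cdot}$ for the matrix $(T_{jjkl})_{k,l}$. In every basis,
\begin{equation}\label{e:Xi}
\|T-T^{(0)}\|^2\le6\sum_j\|T_{jj\cdot\cdot}\|^2\le C\lambda\,\Xi,\qquad\Xi:=\sum_j\big\langle|v_j|^2,\mathcal K|v_j|^2\big\rangle .
\end{equation}
We show that $\Xi\le C\ell^{-2}\sqrt{\log\ell}$ in the standard basis.

The kernel of $\mathcal K$ is invariant under rotations and satisfies
\begin{equation}\label{e:K2}
|K(x,y)|^2=\sum_{j,k}\langle v_j(x),v_k(x)\rangle\,\langle v_j(y),v_k(y)\rangle .
\end{equation}
So $\mathcal K$ acts on the spherical harmonics of degree $n$ as a scalar $\theta_n$, and
\[
0\le\theta_n\le\Gamma_2\le C/\ell,\qquad\sum_n(2n+1)\theta_n^2=\iint|K|^4\le C\ell^{-2}\log\ell .
\]
Splitting the sum at $n=\sqrt{\log\ell}$, we find $\sum_n\theta_n^2\le C\ell^{-2}\sqrt{\log\ell}$.

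For $0\le m\le\ell$, let $h_m$ be the sum of $|v_j|^2$ over the one or two basis functions of order $m$. This function does not depend on the longitude. Since the kernel of $\mathcal K$ is nonnegative,
\[
\Xi\le\sum_m\langle h_m,\mathcal Kh_m\rangle=\sum_n\theta_n\sum_m\langle h_m,Y_{n0}\rangle^2 .
\]
Keeping only the terms $j=k$ in \eqref{e:K2}, we get
\[
\sum_m\langle h_m,Y_{n0}\rangle^2\le2\sum_j\big\langle|v_j|^2,Y_{n0}\big\rangle^2\le2\langle Y_{n0},\mathcal KY_{n0}\rangle=2\theta_n .
\]
Hence $\Xi\le2\sum_n\theta_n^2$, as required, and $\|T-T^{(0)}\|^2\le C\sqrt{\log\ell}$.

A product of four distinct $a_j$ is orthogonal to every function of at most three of them, whatever the value of $\E a^3$. By Lemma \ref{l:wick}-(a),
\[
\E I_4(T)^2=24\|T^{(0)}\|^2+O\big(\|T-T^{(0)}\|^2\big)=24\|T\|^2+O(\sqrt{\log\ell}).
\]
The mean and the variance now follow from Proposition \ref{p:red} and \eqref{e:V}. The central limit theorem follows from \eqref{e:star}, as in Section \ref{ss:any}. \qed

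\subsection{Proof of Theorem \ref{t:basis}}

By \eqref{e:ell}, $\Xi\le\Gamma_2\sum_j\int|v_j|^4\le CN^{-3}\sum_j\|Y_j\|_4^4$. Under the assumption of Point {\bf 1}, \eqref{e:Xi} gives $\|T-T^{(0)}\|^2=o(\log\ell)$. Thus $\omega_0\to1$, which proves Point {\bf 1}.

For Point {\bf 2}, take $D=\Sp$. Since $|\omega_0+\omega_1\mu+\omega_2\mu^2-1|\ge(1-\omega_0)|\mu-1|$, it is enough to find bases with $1-\omega_0\ge c$. By \eqref{e:T3}, this follows from $\sum_j\|T_{jj\cdot\cdot}\|^2\ge c\log\ell$.

For Gaussian coefficients, $M_\ell=I_4(T')$ with $T'_{ijkl}=-\frac1{96}\sqrt{\lambda/2}\int u_iu_ju_ku_l$. Theorem \ref{t:gauss}-{\bf 2} and Proposition \ref{p:red} give $\|T-T'\|^2=o(\log\ell)$, so we may replace $T$ by $T'$. Let $\mathcal P$ be the integral operator with kernel $P_\ell(x\cdot y)^2$. Then $\|T'_{jj\cdot\cdot}\|^2\ge c\langle Y_j^2,\mathcal PY_j^2\rangle$. It therefore suffices to find at least $c\ell$ orthonormal spherical harmonics $Y$ of degree $\ell$ with
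\begin{equation}\label{e:goal}
\langle Y^2,\mathcal PY^2\rangle\ge c\,\ell^{-1}\log\ell,
\end{equation}
and to complete them to a basis.

\medskip
\noindent{\bf Construction.} We orthonormalize Gaussian beams, as in \cite{Ha16}. For $y\in\Sp$, choose an orthonormal frame $(e_1,e_2,y)$. Let $W_y$ be the function $x\mapsto\mathrm{Re}\,(x\cdot e_1+ix\cdot e_2)^\ell$, normalized in $L^2$. Then $W_y(x)^2\le C\sqrt\ell\,(1-(x\cdot y)^2)^\ell$. So, for a large absolute constant $A_1$, the restriction of $W_y$ to the tube $\{|x\cdot y|\le A_1/\sqrt\ell\}$ has norm at least $0.9$.

Two normalized complex beams whose poles are at distance $d$ have an inner product of modulus $\cos^{2\ell}(d/2)$. Hence, for $d=\mathrm{dist}(y,y')\le\pi/2$,
\[
|\langle W_y,W_{y'}\rangle|\le\cos^{2\ell}(d/2)+\sin^{2\ell}(d/2)\le2e^{-\ell d^2/4}.
\]
In a cap of radius $\pi/4$, choose at least $c\ell$ poles at mutual distances at least $A_2/\sqrt\ell$. If $A_2$ is large, the Gram matrix $\mathsf G$ of their beams is within $0.1$ of the identity in operator norm. Applying $\mathsf G^{-1/2}$ gives an orthonormal family, each element of which is within $0.1$ of the corresponding beam. Each element $Y$ thus has at least half of its $L^2$ mass in its tube.

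\medskip
\noindent{\bf Proof of \eqref{e:goal}.} Let $s_n$ be the squared norm of the projection of $Y^2$ on the spherical harmonics of degree $n$. It vanishes for odd $n$. For odd $m\le c\sqrt\ell$, set
\[
\psi(x):=\Big(\frac{\sin m\vartheta}{m\sin\vartheta}\Big)^2,\qquad\sin\vartheta=x\cdot y .
\]
This is a nonnegative polynomial of degree $2m-2$. It satisfies $\|\psi\|_2^2\le C/m$, and $\psi\ge\frac12$ on the tube. Hence $\sum_{n\le2m-2}s_n\ge\langle Y^2,\psi\rangle^2/\|\psi\|_2^2\ge cm$. It follows that $\sum_{n\le m}s_n\ge cm$ for all $1\le m\le\sqrt\ell$.

The operator $\mathcal P$ acts in degree $n$ as the scalar $2\pi\int_{-1}^1P_\ell^2P_n\ge0$. For even $n\le2\ell$, Adams' formula \cite{Ad78} reads
\[
\frac12\int_{-1}^1P_\ell^2P_n=\frac1{2\ell+n+1}\,\frac{\alpha_{\ell-n/2}\,\alpha_{n/2}^2}{\alpha_{\ell+n/2}},\qquad\alpha_k:=4^{-k}\binom{2k}k .
\]
For even $n\le\ell$, this is at least $c/(\ell(n+1))$. Summation by parts gives
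\[
\langle Y^2,\mathcal PY^2\rangle\ge\frac c\ell\sum_{n\le\ell}\frac{s_n}{n+1}\ge\frac c\ell\sum_{1\le m\le\sqrt\ell}\frac1{(m+1)(m+2)}\sum_{n\le m}s_n\ge\frac{c\log\ell}\ell . \qquad\qed
\]

\subsection{Proof of Theorem \ref{t:torus}}

The mean is given by Proposition \ref{p:red}. For $\xi\in\Lambda/\pm$, let $\rho_\xi$ be the sum of the squares of the two coefficients of frequency $\xi$. These $N/2$ variables are i.i.d., with mean $2$ and variance $4\mu$.

We evaluate the form \eqref{e:TD} at $(a_1,\dots,a_N)$. The contribution $(u^\xi,w^\xi)$ of the frequency $\xi$ to $V_x$ satisfies
\[
\int(u^\xi)^2=\frac{\rho_\xi}N,\qquad\int u^\xi w^\xi=0,\qquad\int w^\xi\otimes w^\xi=\frac{2\rho_\xi}N\,\frac{\xi\otimes\xi}{|\xi|^2}.
\]
Recall that four frequencies with zero sum cancel in pairs. Write $V_x=(u,w)$. An ordered pair $\xi\ne\xi'$ contributes to $\int u^4$, $\int u^2|w|^2$ and $\int|w|^4$ the quantity $\rho_\xi\rho_{\xi'}/N^2$ multiplied by $3$, $2$ and $8+4\cos2(\theta_\xi-\theta_{\xi'})$, respectively. Therefore
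\[
\int\mathfrak q(V_x)\,dx=-\frac1{32N^2}\sum_{\xi\ne\xi'}\cos2(\theta_\xi-\theta_{\xi'})\,\rho_\xi\rho_{\xi'}+\frac{\kappa}{N^2}\sum_\xi\rho_\xi^2,
\]
where $\kappa$ is an absolute constant.

Passing to Wick monomials replaces each $\rho_\xi$ by $\rho_\xi-2$ in the first sum. The second sum becomes a sum of independent centred terms, of $L^2$ norm $O(N^{-3/2})$ after division by $N^2$. Set
\[
\zeta:=\frac1{\sqrt{\mu N}}\sum_{\xi\in\Lambda/\pm}(\rho_\xi-2)\,e^{2i\theta_\xi}.
\]
Restoring the diagonal terms costs another $O(N^{-3/2})$. Proposition \ref{p:red} then gives, in $L^2$,
\[
\Len(\To)-\E\Len(\To)=\frac{\mu\sqrt{\lambda/2}}{32N}\big(2-|\zeta|^2\big)+o(\sqrt\lambda/N).
\]
The real and imaginary parts of $\zeta$ have variances $1+\varrho_n$ and $1-\varrho_n$. They are uncorrelated, because $\Lambda$ is symmetric under reflection in the axes. Along any subsequence with $\varrho_n\to\varrho$, Lyapunov's theorem gives
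\[
|\zeta|^2\Law(1+\varrho)X_1^2+(1-\varrho)X_2^2 .
\]
The moments converge as well, since those of $\zeta$ are bounded. The limit has variance $4(1+\varrho^2)$. As $|\varrho_n|\le1$, every subsequence contains such a subsequence, and the theorem follows. \qed

\appendix

\section{Proof of Lemma \ref{l:comp}}

The function $|\E e^{ita}|$ is at most $1-t^2/4$ near $0$, is less than $1$ for $t\ne0$, and decays like a power. After decreasing $\delta$, we may thus assume that $\delta<\frac12$ and
\begin{equation}\label{e:cf}
|\E e^{ita}|\le(1+t^2)^{-\delta},\qquad t\in\R .
\end{equation}
The same bound holds for a standard Gaussian variable.

Let $\Phi,\Phi'$ be the characteristic functions of $Z,Z'$. The numbers $(s\cdot h_j)^2$ are at most $4\eps_0^2|s|^2$, and their sum is at least $|s|^2/2$. By the concavity of $t\mapsto\log(1+t)$,
\begin{equation}\label{e:decay}
|\Phi(s)|,\ |\Phi'(s)|\le(1+4\eps_0^2|s|^2)^{-\delta/(8\eps_0^2)}\le C(1+|s|)^{-q-122},
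\end{equation}
provided that $\eps_0$ is small. So $p$ and $p'$ are bounded in $C^{q+5}$. All moments of $Z$ and $Z'$ are bounded, so $p$ and $p'$ have integral at most $C_m(1+|z|)^{-m}$ on the unit ball centred at $z$. Interpolating between $L^1$ and $C^{q+5}$ on this ball proves (a).

For (b), first let $|s|\le\eps^{-1/4}$. Then $|s\cdot h_j|\le2\eps^{3/4}$, so the logarithms of all the factors of $\Phi$ and $\Phi'$ can be expanded. For $k\ge3$,
\[
\sum_j|s\cdot h_j|^k\le C_k\,\eps^{(3k-8)/4}.
\]
Let $P$ be the Taylor polynomial of degree $39$ of $\log\Phi-\log\Phi'$ at $0$. Its coefficients are constant multiples of differences of cumulants, and are bounded. Its quadratic part is $O(\eps^{1/2})$ in the region considered. There we have
\[
|P(s)|\le C\eps^{1/4},\qquad|\log\Phi(s)-\log\Phi'(s)-P(s)|\le C\eps^{28}.
\]
Define $\Pi$ to be the differential operator with Fourier symbol $\widehat\Pi:=\sum_{i=1}^{111}P^i/i!$. It has degree at most $q$, and its coefficients obey the stated bound. For $|s|\le\eps^{-1/4}$,
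\[
|\Phi-(1+\widehat\Pi)\Phi'|\le C\eps^{28}|\Phi'| .
\]
For $|s|>\eps^{-1/4}$, the left-hand side is at most $C|s|^{-122}$, by \eqref{e:decay}. Since the dimension is at most $6$,
\[
\int(1+|s|)^4\,|\Phi-(1+\widehat\Pi)\Phi'|\,ds\le C\eps^{28}.
\]
Hence $|\nabla^ke|\le C\eps^{28}$ for $k\le4$. By (a), we also have $|\nabla^ke(z)|\le C_m(1+|z|)^{-2m}$. The geometric mean of these two bounds is (b). \qed

\section{Proof of Lemma \ref{l:loc}}

Let $\sigma$ be a geodesic arc of length $\lambda^{-1/2}$. Let $F(t)$ be the restriction of $f$ to the geodesic containing $\sigma$, parametrized with speed $\lambda^{-1/2}$ from an endpoint of $\sigma$. Then $F$ extends to an entire function. Its covariance is stationary, with a spectral measure of mass one supported in $[-1,1]$, so $\E|F(z)|^2\le e^{2|\mathrm{Im}\,z|}$. By subharmonicity, $\E\max_{|z|=2}|F(z)|^2\le C$.

By \eqref{e:cf} and the identity $\sum_ju_j^2=1$, we have $|\E e^{isF(0)}|\le(1+s^2)^{-\delta}$. Esseen's concentration inequality gives, for $0<t\le1$,
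\[
\mathbb P(|F(0)-u|\le t)\le Ct\int_{-1/t}^{1/t}(1+s^2)^{-\delta}ds\le Ct^{2\delta}.
\]
Jensen's formula yields
\[
\#(f^{-1}(u)\cap\sigma)\le\frac1{\log2}\Big(\log\max_{|z|=2}|F(z)-u|-\log|F(0)-u|\Big).
\]
So this count is bounded in $L^4$, uniformly in $\sigma$ and in $|u|\le1$.

Finally, Poincar\'e's integral-geometric formula gives
\[
\mathcal H^1(f^{-1}(u)\cap Q)=c\sqrt\lambda\int\#(f^{-1}(u)\cap Q\cap\sigma)\,d\sigma,
\]
where $\sigma$ has a uniform starting point and a uniform direction. The arcs that meet $Q$ have measure at most $C/\lambda$. Minkowski's inequality concludes the proof. \qed

\section{Proof of Lemma \ref{l:wick}}

Wick monomials of positive degree are centred, by the generating function. We use the diagram formula of \cite{GS86}, which is as follows. Arrange the factors of $m$ Wick monomials in $m$ rows. Their joint cumulant is a sum over the partitions of the factors that connect all the rows and have no block inside a single row. Each partition contributes the product of the joint cumulants of its blocks.

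Since the $a_j$ are independent, a block contributes only when all its indices are equal. So the $m$-th cumulant of $I_k(T)$ is a linear combination, with boundedly many bounded coefficients, of sums of the following form. There is one summation index for each block, the summand is a product of $m$ entries of $T$, and each index appears in at least two of these entries.

We also use an elementary inequality. If each summation index appears in at least two of the arrays $F_1,\dots,F_m$, then
\begin{equation}\label{e:CS}
\Big|\sum\prod_iF_i\Big|\le\prod_i\|F_i\| .
\end{equation}
It follows by summing over one index at a time with the Cauchy--Schwarz inequality. Restricting an array to a diagonal does not increase its norm, so the case $m=2$ proves (a).

For (b), let $m\ge3$, and consider one such sum.

Suppose first that some index $j$ appears in $m'\ge3$ rows. Fix $j$ and apply \eqref{e:CS} to the other indices. Since $\|T_{j\cdots}\|\le\|T\|_*\le\|T\|$, the sum is at most
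\[
\|T\|^{m-m'}\sum_j\|T_{j\cdots}\|^{m'}\le\|T\|_*\|T\|^{m-1}.
\]

Otherwise, every index appears in exactly two rows. The partition connects at least three rows, so some row shares indices with two different rows. Sum over the indices that it shares with one of them. In the first row, these indices occupy a nonempty proper subset of the four positions. That row therefore acts as a submatrix of one of the matrices defining $\|T\|_*$, and the resulting array has norm at most $\|T\|_*\|T\|$. Applying \eqref{e:CS} to this array and the other $m-2$ rows gives the same bound. \qed

\end{document}
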